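\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\rad}{\mathsf{s}}
\newcommand{\Zz}{\mathbb{Z}}

\begin{document}
\title{The ternary divisor function to almost all prime moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every integer $a$ with $0<|a|\le x^{1-\eps}$, we prove the expected
asymptotic formula for the sum of $d_3(n)$ over $n\le x$,
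$n\equiv a\bmod q$, for almost all primes $q\le x^{1-\eps}$. For
$|a|\le x^{1/k-\eps}$ we treat every $d_k$ and save a power of $\log x$.
\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

Let $d_k(n)$ count the ordered factorizations of $n$ into $k$ positive
integers. For $(a,q)=1$, put
\[
E_k(x;q,a)=\sum_{\substack{n\le x\\ n\equiv a\bmod q}}d_k(n)
-\frac1{\varphi(q)}\sum_{\substack{n\le x\\(n,q)=1}}d_k(n).
\]
It is conjectured that
\begin{equation}\label{conj}
E_k(x;q,a)\ll_{A,\eps}\frac{x}{q(\log x)^A}\qquad(q\le x^{\Theta-\eps})
\end{equation}
holds with $\Theta=1$. For $k=3$, Friedlander and Iwaniec \cite{FI}
reached $\Theta=1/2+1/230$, and Heath-Brown \cite{HB} reached $1/2+1/82$.
For prime moduli, Fouvry, Kowalski and Michel \cite{FKM} obtained
$1/2+1/46$. The current record is Sharma's $1/2+1/30=8/15$, valid for
squarefree moduli \cite{Sha}.

We obtain an asymptotic formula in the whole conjectured range, at the
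price of a thin set of exceptional primes.

\begin{theorem}\label{main}
Let $\eps,A>0$ and $x\ge x_0(\eps,A)$. For every integer $a$ with
$0<|a|\le x^{1-\eps}$, there is a set $\mathcal E$ of primes with
$\sum_{q\in\mathcal E}1/q\le(\log x)^{-A}$ such that
\[
|E_3(x;q,a)|\le\eps\,\frac{x(\log x)^2}{q}
\]
for all primes $q\le x^{1-\eps}$ with $q\nmid a$ and $q\notin\mathcal E$.
\end{theorem}

The main term has order $x(\log x)^2/q$, and $x_0$ does not depend on
$a$. In each dyadic interval, the proportion of exceptional primes is
$O((\log x)^{1-A})$.

\subsection{Distribution on average}

For fixed $a$ and on average over prime moduli, the exponent $9/17$ is
proved in \cite{FKM}. To our knowledge, nothing beyond $8/15$ has been
recorded in this setting either. Fouvry and Radziwi\l\l\ \cite{FR}
reached $17/33$ for all $d_k$, with a bounded logarithmic saving, and
Pascadi \cite{Pa} raised the level of the underlying convolution
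estimate to $207/389<8/15$. Our second result is quantitative, and the
moduli need not be prime.

\begin{theorem}\label{average}
Let $k\ge3$ and $\eps,A>0$. For $x\ge2$, $0<|a|\le x^{1/k-\eps}$ and
any set $\mathcal Q$ of positive integers $q\le x^{1-\eps}$ coprime to
$a$, we have
\[
\sum_{q\in\mathcal Q}|E_k(x;q,a)|\ll_{k,\eps,A}
x(\log x)^{k-1-\frac13+\eps}\sum_{q\in\mathcal Q}\frac1q
+\frac{x}{(\log x)^A}.
\]
\end{theorem}

Using \cite{FKM} for $q\le x^{1/2}$, we deduce that the sum of
$|E_3(x;q,a)|$ over all primes $q\le x^{1-\eps}$ not dividing $a$ is
$O(x(\log x)^{5/3+\eps})$.

\begin{remark}
These theorems fall short of \eqref{conj} in two ways. They allow
exceptional moduli, which depend on $a$ and $x$, and their error terms
are weaker. In particular, they do not improve $8/15$ in \eqref{conj}
itself. The loss in the error terms comes only from the terms discarded
in Section~\ref{sec-red}. Everything else is estimated with an
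arbitrary logarithmic saving.
\end{remark}

\subsection{Remarks on the proofs}

Write $n=a+qr$. Most $r$ have a prime factor $b$ of intermediate size.
It is therefore enough to show that $d_k$, minus a simple model, cancels
along $a+bw$ as $b$ varies, for almost all $w$
(Proposition~\ref{typeII}). There are three steps.
\begin{enumerate}
\item Two applications of the Cauchy--Schwarz inequality, the first as
in K\'atai \cite{Ka}, lead to an equation $l'n'-ln=ah_0$. Here $l$ and
$l'$ are products of three primes, and $h_0$ contains a term that is
bilinear in these primes. This term gives cancellation on the minor arcs.
\item The cancellation persists after restriction to multiples of $l$
and $l'$ (Theorem~\ref{transfer}).
\item The major arcs are treated by the method of Matom\"aki and
Radziwi\l\l\ \cite{MR}. For large $a$ we use the Weyl bound of Petrow
and Young \cite{PY}, which is just strong enough when $k=3$.
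\end{enumerate}

The second step belongs to the theory of divisibility graphs of Tao
\cite{Tao}, Helfgott--Radziwi\l\l\ \cite{HR} and Pilatte \cite{Pi}. Its
closest sources are the preprints of OpenAI \cite{O1,O2,O3}. From them
we take the padding of an equation by many small primes, the use of two
ranges of primes, the comparison with an operator free of divisibility
conditions, and the smoothing of a shift by a major arc kernel. We
contribute the bilinear shift of step (1), and a short proof of the
comparison through the matrix Chernoff inequality.

Shifted divisor sums, a closely related subject, are studied in the
recent preprints \cite{HLWW,Wa}. We have not checked whether their
intermediate estimates overlap with ours for fixed $a$. No theorem from
any of these five preprints is used below.

\subsection{Notation}

We write $e(t)=\exp(2\pi it)$, $\tau=d_2$ and $\LL=\log x$, with $x$
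large. The notation $n\sim N$ means $N<n\le2N$. Matrices carry the
operator norm, and arithmetic functions vanish for $n\le0$. We fix
$k\ge3$, $0<\eps<1/(100k)$ and $0<\eta\le\eps/20$, and treat two cases
together:
\[
\text{(I)}\quad 0<|a|\le x^{1/k-\eps};\qquad\qquad
\text{(II)}\quad k=3,\quad 0<|a|\le x^{1-\eps}.
\]
We put $J=\lfloor\LL^\eps\rfloor$ and
\[
\log y_0=\LL^{\eps},\quad \log y=\LL^{1/9},\quad
\log z_0=\LL^{1/9+\eps},\quad \log z=\LL^{4/9-\eps},\quad
\log z_1=\frac{\LL\log k}{\eps\log\LL}.
\]
Let $\cS$ be the set of primes in $(y_0,y]$, and $\cB$ the set of primes
in $(z_0,z]$ not dividing $a$. The functions $\omega_\cS$ and
$\omega_\cB$ count distinct prime factors in these sets. Let $\cD_j$ be
the set of products of $j$ distinct primes of $\cS$. For $j\le J$, its
elements are at most $y^J\le z_0$. An integer is \emph{smooth} if all its
prime factors are $\le z$, and \emph{rough} if all are $>z$. We write
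$n=n_0n_1$ with $n_0$ smooth and $n_1$ rough.

The letter $C$ denotes a constant depending \emph{only on $k$}, which may
change from line to line. Implied constants may depend on all fixed
parameters, but never on $a$, $q$ or $j$. A bound containing
$\LL^{-\infty}$ holds with $\LL^{-A}$ in its place for every fixed $A$. A
function $f$ is \emph{tame} if $f(n)\ll(\tau(n)\LL)^C$ for $n\le x^2$.

\section{Results on divisor functions}

\subsection{Upper bounds}

Let $f$ be multiplicative with $0\le f\le\tau^C$, let $q\le X^{1-\eps}$,
and let $(b,q)=1$. Shiu's theorem \cite{Shiu} gives
\begin{equation}\label{shiu}
\sum_{\substack{n\le X\\ n\equiv b\bmod q}}f(n)\ll_{C,\eps}
\frac{X}{\varphi(q)\log X}\exp\Bigl(\sum_{p\le X}\frac{f(p)}p\Bigr).
\end{equation}
Hence, if $f$ is tame, $X\le x^2$, $q\le X^{1-\eps}$ and
$\tau((b,q))\ll1$, then
\begin{equation}\label{tame}
\sum_{\substack{n\le X\\ n\equiv b\bmod q}}|f(n)|\ll\frac Xq\LL^C.
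\end{equation}
By the Cauchy--Schwarz inequality, a subset of the progression with
$O(Xq^{-1}\LL^{-\infty})$ elements contributes $O(Xq^{-1}\LL^{-\infty})$.
We call such a subset \emph{negligible}.

For any fixed $\lambda>0$, Rankin's trick with exponent
$\lambda/\log z_1$ bounds the sum of $1/d$ over $z_1$-smooth $d>x^\eta$
by $O_\lambda(\LL x^{-\eta\lambda/\log z_1})$. So this sum is
$O(\LL^{-\infty})$. An integer whose $z_1$-smooth part exceeds $x^\eta$
has such a divisor $d\le x^{2\eta}$. These integers are therefore
negligible whenever $(b,q)=1$ and $X\ge qx^{2\eta}$.

\subsection{A model for $d_k$}

Let $L_z(s,\chi)=L(s,\chi)\prod_{p\le z}(1-\chi(p)p^{-s})$ and
$\varkappa=\prod_{p\le z}(1-1/p)$. Write the polar part of $L_z(s,1)^k$
as $\sum_{0\le i<k}c_i(s-1)^{-i-1}$, and put
\[
\sP(u)=\sum_{0\le i<k}\frac{c_iu^i}{\varkappa\, i!}.
\]
On the circle $|s-1|=1/\log z$ we have $L_z(s,1)\ll1$. Thus
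$c_i\ll(\log z)^{-i-1}$, and
\begin{equation}\label{Pbound}
\sP(\log n)\ll(\LL/\log z)^{k-1}\qquad(n\le x^2).
\end{equation}

We define three functions supported on rough integers. The first is
$\rho_0(n)=d_k(n)-\sP(\log n)$. In Case (I), put $\rho_1=0$. In Case
(II), let $M_0=x^{1/3+5\eta}$, and let $d_3^{\rm bal}(n)$ count the
factorizations $n=m_1m_2m_3$ with all $m_i\le M_0$. Put
\[
\rho_1(n)=d_3^{\rm bal}(n)-\tfrac12\varkappa^2\log^2(M_0^3/n)
\]
for rough $n\ge x^{1-3\eta}$, and $\rho_1(n)=0$ otherwise. In both cases
let $\rho=\rho_0-\rho_1$.

\begin{lemma}\label{model}
Let $\chi$ have modulus at most $x$ and conductor at most $\LL^A$. For
$x^{1/4}\le X\le2x$ and $i=0,1$, we have
$\sum_{n\le X}\rho_i(n)\chi(n)\ll X\LL^{-\infty}$.
\end{lemma}

\begin{proof}
The integers sharing a prime factor $>z$ with the modulus are
negligible, so we may assume that $\chi$ is primitive. The Dirichlet
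series of $\rho_0\chi$ is $L_z(s,\chi)^k-\sP(-d/ds)L_z(s,\chi)$, which is
entire by the choice of $\sP$. We have $L_z(s,\chi)\ll\LL^C$ when
$\Re s\ge1-2/\log z$, $|\Im s|\le2z$ and $|s-1|\ge1/(2\log z)$. Apply
Perron's formula at height $z$ and move the contour to
$\Re s=1-1/\log z$. This gives the bound
$X\LL^C(z^{-1/4}+X^{-1/\log z})$, proving the case $i=0$.

The same argument shows that the sum of $\chi(m)$ over rough $m\le X$ is
$1_{\chi=1}\varkappa X+O(X\LL^{-\infty})$. In $\rho_1$, all the $m_i$ are
at least $x^{1/3-13\eta}>x^{1/4}$. We may thus replace the three sums by
integrals, one at a time. The main term is
\[
1_{\chi=1}\,\varkappa^3\int_{x^{1-3\eta}\le\xi\le X}
\tfrac12\log^2(M_0^3/\xi)\,d\xi .
\]
By partial summation, it cancels with the main term of the second part
of $\rho_1$.
\end{proof}

\subsection{Oscillation}

Put $\fc(\chi,t)=f(1+|t|)$, where $f$ is the conductor of $\chi$.

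\begin{lemma}\label{charsum}
There is $\delta=\delta(\eta)\in(0,\eta/16]$ with the following property.
Let $\chi$ be primitive modulo $f$, with $\fc=\fc(\chi,t)\le x^2$. If
$M\ge x^\eta\min(f,\fc^{1/3})$, then for any interval $I\subset(M,2M]$,
\[
\sum_{m\in I}\chi(m)m^{it}\ll M\fc^{-2\delta}.
\]
\end{lemma}

\begin{proof}
Suppose that $M\ge fx^\eta$. If $f>1$ and $|t|\le x^{\eta/2}$, partial
summation gives $O(f(1+|t|))=O(Mx^{-\eta/2})$. Otherwise we split into
classes modulo $f$. Since $M/f\ge x^\eta$ and $|t|\le x^2$, the
Kusmin--Landau and van der Corput estimates \cite[Ch.~8]{IK} give
$O(M(1+|t|)^{-\delta'})$ with $\delta'=\delta'(\eta)>0$. This suffices.

Suppose that $M\ge\fc^{1/3}x^\eta$. Petrow and Young \cite{PY} proved
that $L(\frac12+iu,\chi)\ll_{\eps'}(f(1+|u|))^{1/6+\eps'}$ for all $\chi$,
$u$ and $\eps'>0$. Smooth the endpoints of $I$ over a length
$Mx^{-\eta/4}$, apply Mellin inversion, and move to the critical line.
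The sum is
\[
\ll Mx^{-\eta/4}+M^{1/2}\fc^{1/6}x^{\eta/4}+1_{f=1}M/(1+|t|),
\]
which again suffices.
\end{proof}

For $x^{1-2\eta}\le V\le x$, we call $g_0$ \emph{admissible at scale $V$}
if $g_0(v)=\lambda(v_0)\rho(v_1)1_I(v)$, where $|\lambda|\le d_k$ and
$I\subset(V,2V]$ is an interval.

\begin{lemma}\label{osc}
An admissible $g_0$ is a sum $g_1+g_2$ of tame functions supported in
$(V,2V]$, such that $\|g_2\|_1\ll V\LL^{-\infty}$ and
\[
\sum_vg_1(v)\chi(v)v^{it}\ll V\LL^{-\infty}\fc(\chi,t)^{-\delta}
\]
whenever $\chi$ has modulus $W\le|a|\LL^A$ and
$\fc(\chi,t)\le x^{1+\eta}$.
\end{lemma}

\begin{proof}
Put the terms with $v_0>x^\eta$ into $g_2$. For the others,
$v_1\ge x^{1-3\eta}$. Then $\rho(v_1)$ is the number of factorizations
$v_1=m_1\cdots m_k$, with $\max m_i>M_0$ in Case (II), minus a polynomial
in $\log v_1$ with coefficients $O(\LL^C)$. Let $m$ be the largest $m_i$,
taking the first in case of a tie. In the polynomial term, let $m=v_1$.
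Detect the roughness of $m$ by summing $\mu(d)$ over smooth $d\mid m$,
and put the terms with $d>x^\eta$ into $g_2$ as well. Then $g_2$ is tame
with negligible support.

In $g_1$, fix all variables except $m/d$. This variable runs over an
interval in $(M,2M]$, where $V/M$ is the product of the others. It is at
least $x^{1/k-2\eta}$ in Case (I), and at least $x^{1/3+4\eta}$ in Case
(II). We pass to the primitive character by M\"obius inversion over
$d'\mid W$. The divisors $d'>x^\eta$ contribute $O(Mx^{-\eta/2})$, and
Lemma~\ref{charsum} applies to the others. Summing over the remaining
variables gives $O(V\LL^C\fc^{-2\delta})$.

This saves any prescribed power of $\LL$ if $\fc>\LL^{A'}$ with $A'$
large. If $\fc\le\LL^{A'}$, we replace $g_1$ by $g_0$, fix
$v_0\le x^\eta$, and use Lemma~\ref{model} with partial summation.
\end{proof}

\subsection{Short progressions}

\begin{lemma}\label{short}
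Let $F=\kappa*\alpha*g_0$, where
\begin{itemize}
\item[-] $|\kappa|\le1$, and $\kappa$ is supported on primes $p\sim B$ of
$\cB$;
\item[-] $\alpha$ is tame, and is supported on integers in $(L,16L]$ with
no prime factor $\le y_0$, where $1\le L\le z^5$;
\item[-] $g_0$ is admissible at a scale $V\ge x^{1-2\eta}y_0$.
\end{itemize}
Put $Z=BLV$. Let $W,Y$ be positive integers with $W\le|a|\LL^A$,
$Y\ge Bz_0$ and $x^{1-\eta}\le Z/Y\le x\LL^A$. Then
\[
\sum_{u\in\Zz}\Bigl|\sum_{1\le h\le Y}F(u+Wh)\Bigr|^2\ll ZY^2\LL^{-\infty}.
\]
\end{lemma}

\begin{proof}
Let $d=(u,W)$. Rankin's trick with exponent $1/\log\LL$ gives
$\sum_{d\mid W,\,d>y_0}1/d\ll\LL^{-\infty}$, so we may discard $d>y_0$.
For $d\le y_0$ we have $F(d\,\cdot)=\kappa*\alpha*g_0(d\,\cdot)$, and
$g_0(d\,\cdot)/d_k(d)$ is admissible at scale $V/d$. Also
$\sum_{d\mid W}d_k(d)^2/d\ll\LL^C$. Dividing $V,Z,W$ by $d$, we are
reduced to the terms with $(u,W)=1$. We still have
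$10W\le Z/Y\le x\LL^A$.

Replacing $g_0$ by the function $g_1$ of Lemma~\ref{osc} changes $F$ by a
tame function $F_2$ with
$\|F_2\|_2^2\le\|F_2\|_1^{1/2}\|F_2\|_3^{3/2}\ll Z\LL^{-\infty}$. We make
this replacement.

Write $\widehat f(\chi,t)=\sum f(n)\chi(n)n^{it}$ and $T_0=Z/(WY)$. By
orthogonality and the Parseval bound for short sums (as in
\cite[Lemma~14]{MR}), our sum is
\[
\frac1{W\varphi(W)}\sum_{\chi\bmod W}\int
\Bigl|\sum_{\xi<n\le\xi+WY}F(n)\chi(n)\Bigr|^2d\xi
\ll\frac{Y^2\LL}{Z}\sum_{\chi\bmod W}\int|\widehat F(\chi,t)|^2
\min\Bigl(1,\frac{T_0}{|t|}\Bigr)^2dt.
\]
We must show that the last sum is $O(Z^2\LL^{-\infty})$. For $f$
supported in $[1,N]$ and $T\ge1$, we have
\begin{equation}\label{mvt}
\sum_{\chi\bmod W}\int_{-T}^T|\widehat f|^2dt\ll(WT+N)\|f\|_2^2,\qquad
\sum_{r\le T}\ \sideset{}{^*}\sum_{\chi\bmod r}\int_{-T}^T|\widehat f|^2dt
\ll(T^3+N)\|f\|_2^2,
\end{equation}
where the star indicates primitive characters \cite[Ch.~6, 7]{Mo}.

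Let $\Lambda$ be an arbitrary fixed power of $\LL$. By the first bound,
the range $|t|>\Lambda T_0$ contributes $O(Z^2\LL^C/\Lambda)$. Next, take
$|t|\le\Lambda T_0$ and $|\widehat\kappa|\le B/\Lambda$. Since
$W\Lambda T_0\le Z/B$, the first bound applied to $\alpha*g_1$ shows that
these pairs $(\chi,t)$ contribute $O(Z^2\LL^C/\Lambda^2)$.

The remaining pairs satisfy $|\widehat\kappa|>B/\Lambda$ and
$\fc\le x^{1+\eta}$. For $2\le T\le x^2$, let
$\nu=\lceil3\log T/\log B\rceil$. Apply the second bound in \eqref{mvt}
to the $\nu$-th convolution power of $\kappa1_{p\nmid W}$. It shows that
the remaining pairs with $\fc\le T$ have total measure
\[
\ll(\Lambda/B)^{2\nu}(2B)^\nu\,\nu!\,B^\nu\le(2\nu\Lambda^2)^\nu
\ll\LL\Lambda^2T^\delta .
\]
By Lemma~\ref{osc}, $|\widehat F|^2\ll Z^2\LL^{-\infty}\fc^{-2\delta}$ on
these pairs. Summing dyadically over $\fc$ finishes the proof.
\end{proof}

\section{Results on random restrictions}\label{sec-random}

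In this section, $\cB_1,\dots,\cB_6$ are pairwise disjoint subsets of
$\cB$, with $\cB_i\subset(P_i,2P_i]$, $z_0/2\le P_i\le z$ and
$P_1P_2P_3=P_4P_5P_6=P$. For $p_i\in\cB_i$, we write
\[
\bp=(p_1,p_2,p_3),\quad \bp'=(p_4,p_5,p_6),\quad
l=p_1p_2p_3,\quad l'=p_4p_5p_6.
\]
We put $m=\lceil\LL^{4/9-\eps/2}\rceil$, so that $m/\log z\to\infty$ and
$m\log z=o(\LL^{8/9})$.

\subsection{Two probabilistic lemmas}

\begin{lemma}\label{restrict}
Let $\sA$ be a matrix with at most $e^m$ rows and at most $e^m$ columns.
Suppose that each row carries labels $(p_i,\xi_i)$ for $i=1,2,3$, and
each column for $i=4,5,6$, where $p_i\in\cB_i$ and
$\xi_i\in\Zz/p_i\Zz$. For $I\subset\{1,\dots,6\}$, let $\|\sA\|_I$ be the
largest norm of a submatrix obtained by prescribing the labels with index
in $I$.

Choose independent uniform classes $\omega_p\in\Zz/p\Zz$. Let
$\sA_\omega$ consist of the rows and columns all of whose labels have the
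form $(p,\omega_p)$. Then
\[
\bigl(\mathbb E\|\sA_\omega\|^{2m}\bigr)^{1/2m}\ll
m^3\max_I\ \|\sA\|_I\prod_{i\notin I}P_i^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $X_p$ be independent positive semidefinite random matrices of size at
most $e^m$, with $\|X_p\|\le R$ and $\|\sum\mathbb EX_p\|\le\mu$. The
matrix Chernoff inequality \cite[Theorem~1.1]{Tr} gives
\[
\mathbb P\Bigl(\Bigl\|\sum X_p\Bigr\|\ge t\Bigr)\le e^m(e\mu/t)^{t/R}
\le e^{m-t/R}\qquad(t\ge e^2\mu).
\]
Hence $(\mathbb E\|\sum X_p\|^m)^{1/m}\ll\mu+mR$.

First impose the condition on only one label, of index $i$. Transposing
if necessary, we may suppose that it labels columns. Let $\sA_{p,\xi}$ be
the block of columns with label $(p,\xi)$, and let $\sA'$ be the
restricted matrix. Then
$\sA'\sA'^*=\sum_p\sA_{p,\omega_p}\sA_{p,\omega_p}^*$, and the mean of
this sum is at most $\sA\sA^*/P_i$. Therefore
\[
\bigl(\mathbb E\|\sA'\|^{2m}\bigr)^{1/2m}\ll
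P_i^{-1/2}\|\sA\|+m^{1/2}\max_{p,\xi}\|\sA_{p,\xi}\|.
\]
Since the $\cB_i$ are disjoint, we can apply this conditionally on the
other five restrictions. There are at most $z^2\le e^m$ pairs $(p,\xi)$,
so the $L^{2m}$-norm of the maximum is at most $e^{1/2}$ times the
largest $L^{2m}$-norm. Iterating over the six indices gives the lemma.
\end{proof}

\begin{lemma}\label{indep}
Let $t_1,\dots,t_{2m}$ be integers, and let $W\le x^{1/10}$. Suppose that
$|\Phi(u)|\le1$, and that $\Phi(u)$ depends only on $u\bmod W$ and on the
sets $\xi_p(u)=\{i:p\mid u+t_i\}$, $p\in\cS$. Then the mean of $\Phi$
over any interval of length $\ge x^{1/2}$ differs from its mean over a
period by $O(\exp(-\LL^{8/9}/10))$.
\end{lemma}

\begin{proof}
View $\Phi$ as a function of $u\bmod W$ and $(\xi_p)$, extended by zero
to data that do not occur. For $E\subset\cS$, define $\Phi_E$ by
replacing $\xi_p$ with $\emptyset$ for $p\notin E$. Put
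$\Psi_E=\sum_{E'\subset E}(-1)^{|E\setminus E'|}\Phi_{E'}$. Then
$\Phi=\sum_E\Psi_E$ and $|\Psi_E|\le2^{|E|}$. Moreover $\Psi_E(u)=0$
unless $E\subset E(u):=\{p:\xi_p(u)\ne\emptyset\}$. With
$\nu=\lfloor\LL^{8/9}/10\rfloor$, we claim that
\[
\Bigl|\Phi(u)-\sum_{|E|<\nu}\Psi_E(u)\Bigr|\le
3^\nu\sum_{|E|=\nu}1_{E\subset E(u)}.
\]
Indeed, the left side vanishes if $n=|E(u)|<\nu$. Otherwise it is at most
$1+\sum_{i<\nu}2^i\binom ni$, and $\binom ni\le\binom n\nu\binom\nu i$.

Each of the two sums over $E$ has at most $y^\nu\le x^{1/10}$ terms, and
each term has period at most $Wy^\nu$. So replacing the interval by a
period costs $O(3^\nu Wy^{2\nu}x^{-1/2})=O(x^{-1/10})$. Over a period,
the right side has mean at most
$(6m\sum_{p\in\cS}1/p)^\nu/\nu!\le e^{-\nu}$.
\end{proof}

\subsection{The comparison theorem}

Let $K\ge1$ be fixed, let $K\le j\le J$, and let $x^{1-\eta}\le X\le x$.
Let $g=\sigma*g_*$, where $|\sigma|\le k^j$ and $\sigma$ is supported on
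$s\in\cD_j$ with $s\sim S$. Assume that $g_*$ is tame, and is supported
on integers $\le4X/S$ with no prime factor in $\cS$. Since
$k^j\le\tau(s)^k$, the function $g$ is tame, uniformly in $j$.

For a kernel $\cK(\bp,\bp',h)$ with $h\in\Zz$, put
\[
\Sigma(\cK)=\sum_{\bp,\bp',h}\cK(\bp,\bp',h)
\sum_{l'n'-ln=ah}g(n)\overline{g(n')}.
\]
In the inner sum, $n$ lies in one class modulo $l'$, and $n'$ in one
class modulo $l$. Each determines the other. By \eqref{tame} we get, even
with absolute values on every term,
\begin{equation}\label{trivial}
\Sigma(\cK)\ll XP^{-1}\LL^C\|\cK\|_1.
\end{equation}
The \emph{symbol} of $\cK$ at $\alpha\in\mathbb R$ is the matrix
$(\sum_h\cK(\bp,\bp',h)e(\alpha h))_{\bp,\bp'}$.

\begin{theorem}\label{transfer}
Suppose that $\cK$ is supported on $|h|\le z^4$ and $(h,ll')=1$. Suppose
that $\sum_h|\cK(\bp,\bp',h)|\le M$ for all $\bp,\bp'$, where
$1\le M\le z$, and that the symbol has norm at most $\vartheta P$ for
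every $\alpha$. Then
\[
\Sigma(\cK)\ll XP\LL^C\bigl(\vartheta+M\LL^{-\eps K/2}\bigr).
\]
\end{theorem}

\begin{proof}
\emph{Step 1: padding.} Put $\Pi_i=\sum_{D\in\cD_i}1/D$ and
$N=\binom{J+j}{J}$. Then $\LL^{\eps K}\ll N\le z$. Expanding products
gives
\begin{equation}\label{Pi}
N\Pi_{J+j}\le\Pi_J\Pi_j,\qquad
k^{2j}\Pi_j\le\prod_{p\in\cS}\Bigl(1+\frac{k^2}p\Bigr)\ll\LL^C,\qquad
\Pi_{J-1}\le J\Pi_J.
\end{equation}
Each $n$ in the support of $g$ is uniquely $sv$ with
$g(n)=\sigma(s)g_*(v)$. We write $n'=s'v'$ in the same way. Let $\Sigma'$
be $\Sigma(\cK)$ with the additional weight
\[
\sum_{\substack{D\in\cD_J\\(D,ss')=1}}\frac1D
=\Pi_J\bigl(1+O(J^2/y_0)\bigr).
\]
By \eqref{trivial},
\begin{equation}\label{padded}
\Sigma(\cK)=\Sigma'/\Pi_J+O(XPM\LL^{-\infty}).
\end{equation}

Let $\rad(u)$ be the product of the primes of $\cS$ dividing $u$, and let
$\Omega=\{u\in\Zz:\rad(u)\in\cD_{J+j}\}$. Put
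$\tilde\sigma(s)=k^{-j}(s/2S)^{1/2}\sigma(s)$, so that
$|\tilde\sigma|\le1$. For $u,u'\in\Omega$, define
\begin{align*}
F(u,\bp)&=1_{l\mid u}\,k^j\Bigl(\frac{2S}{\rad(u)}\Bigr)^{1/2}
g_*\Bigl(\frac{u}{l\,\rad(u)}\Bigr),\\
\sT(u,\bp;u',\bp')&=\sum_{\substack{D\in\cD_J,\ h\in\Zz\\
D\mid u,\ u'=u+aDh}}\tilde\sigma\Bigl(\frac{\rad(u)}D\Bigr)
\overline{\tilde\sigma\Bigl(\frac{\rad(u')}D\Bigr)}\,\cK(\bp,\bp',h).
\end{align*}
Define $F(u',\bp')$ likewise, and extend everything by zero outside
$\Omega$. The substitution $u=Dln$, $u'=Dl'n'$ gives the identity
\[
\Sigma'=\sum_{u,\bp,u',\bp'}F(u,\bp)\,\sT(u,\bp;u',\bp')\,
\overline{F(u',\bp')}.
\]
The function $F$ is supported on $0<u\le Xz^4$ and is $O(z\tau(u)^C)$.
Summing over both kinds of triples, we have
$\|F\|_2^2\ll k^{2j}\Pi_{J+j}XP\LL^C$. Hence, by \eqref{Pi},
\begin{equation}\label{Fnorm}
N\|F\|_2^2\ll\Pi_JXP\LL^C.
\end{equation}

\emph{Step 2: two bounds for $\sT$.} For fixed $D$, the corresponding
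part of $\sT$ is a convolution operator on $D\Zz$, multiplied on each
side by a function bounded by $1$. By Plancherel's formula, its norm is
at most $\vartheta P$. Each $u\in\Omega$ is divisible by exactly $N$
elements of $\cD_J$. The Cauchy--Schwarz inequality in $D$ thus gives
\begin{equation}\label{ideal}
\|\sT\|\le\vartheta PN.
\end{equation}

Now let $I\ne\emptyset$. For $i\in I$, prescribe $p_i$ and the class
modulo $p_i$ of $u$ (if $i\le3$) or of $u'$ (if $i\ge4$). The absolute
row sums of the resulting submatrix are at most
$MN\prod_{i\ge4,\,i\notin I}P_i$. If $I$ contains some $i\ge4$, the
factor $N$ can be omitted. Indeed, given $u,\bp,\bp',h$, the class of
$u+aDh$ modulo $p_i$ determines $D$, because $p_i\nmid ah$ and
$D\le z_0<p_i$. The column sums behave symmetrically. By Schur's test,
\begin{equation}\label{schur}
\|\sT\|_I\le MN^{1/2}\prod_{i\notin I}P_i^{1/2}.
\end{equation}

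\emph{Step 3: windows.} Let $H=\lceil z^5\rceil$. For $u\in\Zz$, let
$\sT[u]$ be the matrix with rows $(t,\bp)$ and columns $(t',\bp')$, where
$|t|,|t'|\le2H$, whose entries are
\[
\sT(u+at,\bp;u+at',\bp')\,1_{l\mid u+at}\,1_{l'\mid u+at'}.
\]
It has at most $z^9\le e^m$ rows and columns, and its entries are at most
$MN\le z^2$ in modulus.

First take $u$ uniformly modulo $\prod_{p\in\cS\cup\cB}p$, and condition
on its classes modulo the primes of $\cS$. Without the two indicator
functions, the matrix is then a fixed submatrix of $\sT$. The indicator
functions perform the restriction of Lemma~\ref{restrict}, with
$\xi_i=at$ or $at'$ and $\omega_p=-u$. By \eqref{ideal} and
\eqref{schur},
\[
\mathbb E\operatorname{tr}\bigl((\sT[u]\sT[u]^*)^m\bigr)\le e^m\Gamma^{2m},
\qquad \Gamma=\LL^2(\vartheta N+MN^{1/2})\ge1.
\]
The trace is a sum of $z^{O(m)}$ products of $2m$ entries. Each product
is $z^{O(m)}$ times a function of the kind in Lemma~\ref{indep}, with
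$W\le z^{6m}$. Since $m\log z=o(\LL^{8/9})$, the mean of the trace
changes by at most $1$ if we instead take $u$ uniformly in $|u|\le Xz^6$.
By Markov's inequality, $\|\sT[u]\|\le e\Gamma$ for all such $u$ outside
a set $\mathcal U$ with $O(Xz^6e^{-m})$ elements.

\emph{Step 4: summation.} Every integer has $H$ representations $u+at$
with $1\le t\le H$. In the definition of $\sT$ we have $|Dh|\le H$. Also
$|a|\le X$. It follows that
\[
|\Sigma'|\le\frac1H\sum_{|u|\le Xz^6}\|\sT[u]\|\sum_{|t|\le2H}
\Bigl(\sum_{\bp}|F(u+at,\bp)|^2+\sum_{\bp'}|F(u+at,\bp')|^2\Bigr).
\]
The terms with $u\notin\mathcal U$ give $O(\Gamma\|F\|_2^2)$. By the
Cauchy--Schwarz inequality, the others give
$O(Xz^{O(1)}e^{-m/2})=O(Xz^{-2})$. Since $\Pi_J\ge1/z$, the theorem
follows from \eqref{padded} and \eqref{Fnorm}.
\end{proof}

\section{Preliminary reductions}\label{sec-red}

Put $d_k^\sharp(n)=d_k(n_0)\sP(\log n_1)$ and
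$d_k^\flat(n)=d_k(n_0)\rho(n_1)$. Then
\[
d_k(n)=d_k^\sharp(n)+d_k(n_0)\rho_1(n_1)+d_k^\flat(n).
\]
Fix $K\ge1$. We extract prime factors by Ramar\'e's weights, as in
\cite{MR}. For $r,n\ge1$, let
\[
\mathsf w(r)=\sum_{\substack{r=br'\\ b\in\cB}}\frac1{1+\omega_\cB(r')}\le1,
\qquad
\mathsf g(n)=\sum_{K\le j\le J}k^{j+1}
\sum_{\substack{n=scv,\ s\in\cD_j\\ c\in\cB,\ \omega_\cS(v)=0}}
\frac{d_k^\flat(v)}{1+\omega_\cB(v)}.
\]
Finally, put
\[
E^*(q)=\sum_{\substack{r\ge1\\ a+qr\le x}}\mathsf w(r)\,\mathsf g(a+qr).
\]

\begin{lemma}\label{reduce}
For $q\le x^{1-\eps}$ coprime to $a$, we have
\[
E_k(x;q,a)=E^*(q)+O\Bigl(\frac xq\LL^{k-\frac43+5\eps}\Bigr)
+O_\eps\Bigl(\eta^{2/3}\frac{x\LL^2}{\varphi(q)}\Bigr).
\]
The last term occurs only in Case \emph{(II)}, and its implied constant
depends only on $\eps$.
\end{lemma}

\begin{proof}
\emph{The model.} We have
$d_k^\sharp(n)=\sum_{n=dd'm}d_k(d)\mu(d')\sP(\log d'm)$, with $d,d'$
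smooth. The terms with $dd'>x^\eta$ are negligible in each reduced class.
In the other terms, the sums over $m$ in two classes modulo $q$ differ by
$O(\LL^C)$. So the sum of $d_k^\sharp$ over a reduced class is
independent of the class, up to $O(xq^{-1}\LL^{-\infty})$.

Next, fix $n_0\le x^\eta$ and apply Lemma~\ref{model} with the principal
character modulo $q$. This gives
$\sum_{n\le x,\,(n,q)=1}(d_k-d_k^\sharp)(n)\ll x\LL^{-\infty}$. Thus
\[
E_k(x;q,a)=\sum_{\substack{n\le x\\ n\equiv a\bmod q}}
\bigl(d_k(n_0)\rho_1(n_1)+d_k^\flat(n)\bigr)+O(xq^{-1}\LL^{-\infty}).
\]

\emph{Balanced factorizations, in Case (II).} By \eqref{shiu}, the
logarithmic part of $\rho_1$ contributes
$O_\eps(\eta^2x\LL^2/\varphi(q))$. In the other part,
$|\log(m_1/M_0)|\le1/T$, where $T=(18\eta\LL)^{-1}$. Majorizing this
condition by the Fej\'er kernel gives
\[
d_3(n_0)d_3^{\rm bal}(n_1)\ll\frac1T\int_{-T}^Tf_t(n)\,dt,\qquad
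f_t(n)=d_3(n_0)\Bigl|\sum_{m_1m_2m_3=n_1}m_1^{it}\Bigr|.
\]
The function $f_t\le d_3$ is multiplicative. For $p>z$ we have
$f_t(p)=|2+p^{it}|\le3-\frac23(1-\cos(t\log p))$. If $1/\LL\le|t|\le T$,
the prime number theorem gives
\[
\sum_{\exp(1/|t|)<p\le x}\frac{1-\cos(t\log p)}p=\log(|t|\LL)+O(1).
\]
By \eqref{shiu}, the sum of $f_t$ over our progression is therefore
$O_\eps((1+|t|\LL)^{-2/3}x\LL^2/\varphi(q))$. Averaging over $t$ gives
the last term of the lemma.

\emph{Missing prime factors.} Write $n=a+qr$. We discard the $n$ for
which $r\le0$, or $\omega_\cS(n)>J$, or $p^2$ divides $n$ or $r$ for some
$p\in\cS\cup\cB$. These form a negligible set. (For the second condition,
use $\tau(n)>2^J$ and \eqref{tame}.) For the remaining $n$, the product
$\mathsf w(r)\mathsf g(n)$ vanishes if
\begin{equation}\label{atypical}
\omega_\cS(n)<K\quad\text{or}\quad\omega_\cB(n)=0
\quad\text{or}\quad\omega_\cB(r)=0,
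\end{equation}
and equals $d_k^\flat(n)$ otherwise.

Let $n_{[Z]}$ be the $Z$-smooth part of $n$. By the choice of $z_1$ and
by \eqref{Pbound},
\[
d_k^\flat(n)\ll\LL^\eps d_k(n_{[z_1]})+(\LL/\log z)^{k-1}d_k(n_{[z]}).
\]
It is thus enough to show, for $Z\in\{z,z_1\}$, that the sum of
$d_k(n_{[Z]})$ over the $n$ satisfying \eqref{atypical} is
\begin{equation}\label{goal}
\ll xq^{-1}(\log Z)^{k-1}\LL^{-1/3+4\eps}.
\end{equation}
We have $\sum_{p\in\cS}1/p=(\frac19-\eps)\log\LL+O(1)$ and
$\sum_{p\in\cB}1/p=(\frac13-2\eps)\log\LL+O(1)$. For the first two
conditions, apply \eqref{shiu} to $d_k(n_{[Z]})\eps^{\omega_\cS(n)}$ and
to $d_k(n_{[Z]})\eps^{\omega_\cB(n)}$. This saves at least
$\LL^{k(1-\eps)(1/9-\eps)}$, which gives \eqref{goal} because $k\ge3$.

For the third condition, we may assume that $n_{[Z]}\le x^\eta$. Write
$d_k(n_{[Z]})=\sum_{d\mid n_{[Z]}}d_{k-1}(d)$. The condition $d\mid a+qr$
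forces $(d,q)=1$, and puts $r\le2x/q$ in one class modulo $d$. Since
$x/(qd)\ge x^{\eps/2}$, the upper bound sieve shows that the number of
such $r$ with $\omega_\cB(r)=0$ is
\[
\ll\frac x{qd}\prod_{p\in\cB,\ p\nmid d}\Bigl(1-\frac1p\Bigr)
\ll\frac x{qd}\LL^{-1/3+2\eps}.
\]
Summing over $Z$-smooth $d$ gives \eqref{goal}.
\end{proof}

\section{Conclusion of the proofs of Theorems \ref{main} and
\ref{average}}

The following estimate is proved in the last section.

\begin{proposition}\label{typeII}
For every $A>0$ there is $K=K(A,k,\eps)$ with the following property. Let
$g=\sigma*\gamma*g_0$ and $\beta$ be such that
\begin{itemize}
\item[-] $|\sigma|\le k^j$, and $\sigma$ is supported on $s\in\cD_j$ with
$s\sim S$, where $K\le j\le J$;
\item[-] $|\beta|,|\gamma|\le1$, and they are supported on primes
$b\sim B$ and $c\sim B'$ of $\cB$ respectively, where
$z_0/2\le B,B'\le z$;
\item[-] $g_0$ is admissible at scale $V$, and is supported on integers
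with no prime factor in $\cS$.
\end{itemize}
If $X=SB'V$ satisfies $x^{1-\eta}\le X\le x$, then
\[
\Sigma_1:=\sum_{w\in\Zz}\Bigl|\sum_b\beta(b)g(a+bw)\Bigr|^2\ll XB\LL^{-A}.
\]
\end{proposition}

We claim that for any $A>0$, if $K$ is large enough, then
\begin{equation}\label{EH}
\sum_{q\le x^{1-\eps}}|E^*(q)|\ll x\LL^{-A}.
\end{equation}
Replace the absolute values by coefficients of modulus $1$, open
$\mathsf w(r)$, and put $w=qr'$. The left side becomes
\[
\sum_{b\in\cB}\ \sum_{\substack{w\ge1\\ a+bw\le x}}\phi(w)\,
\mathsf g(a+bw),\qquad|\phi|\le\tau.
\]
In $\mathsf g$, fix $j$ and split $s,c,v$ into intervals $(S,\Delta S]$,
$(B',\Delta B']$ and $(V,\Delta V]$, where $\Delta=1+\LL^{-A_1}$. Split
$b$ dyadically. This produces $O(\LL^{3A_1+5})$ pieces.

We keep the pieces with $x^{1-\eta}\le SB'V\le x\Delta^{-3}$. The others
involve only $n\le2x^{1-\eta}$ or $x\Delta^{-3}<n\le x$, with total
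weight $O((\tau(n)\tau(n-a)\LL)^C)$. By the Cauchy--Schwarz inequality
they contribute $O(x\LL^{C-A_1/2})$, which is acceptable if $A_1$ is
large.

In the pieces that we keep, the condition $a+bw\le x$ is automatic,
$w\ll X/B$, and the coefficient of $v$ is admissible. By the
Cauchy--Schwarz inequality in $w$, each piece is
$O((X\LL^C\Sigma_1/B)^{1/2})$. Proposition~\ref{typeII}, with a
sufficiently large exponent, now gives \eqref{EH}.

It suffices to prove the theorems for small $\eps$. Theorem~\ref{average}
follows from \eqref{EH} and Lemma~\ref{reduce} in Case (I), applied with
$\eps/5$ in place of $\eps$.

For Theorem~\ref{main}, work in Case (II). Choose $\eta$ so small that
the last term in Lemma~\ref{reduce} is at most $\eps x\LL^2/(2q)$ for
prime $q$. Let $\mathcal E$ be the set of primes $q\le x^{1-\eps}$ with
$|E^*(q)|>x/q$. By \eqref{EH} with $A+1$ in place of $A$, we have
$\sum_{q\in\mathcal E}1/q\le\LL^{-A}$ for large $x$. For the other
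primes, Lemma~\ref{reduce} gives the required bound. \qed

\section{Proof of Proposition \ref{typeII}}

Put $P=B^2B'$ and $(P_1,\dots,P_6)=(B,B',B,B,B',B)$. The function $g$ has
the form required in Section~\ref{sec-random}, with $g_*=\gamma*g_0$.

\subsection{Creating a bilinear shift}

Opening the square gives $\Sigma_1=\sum_u\overline{g(u)}G(u)$, where
\[
G(u)=\sum_{\substack{b,w\\ a+bw=u}}\overline{\beta(b)}
\sum_{b'}\beta(b')g(a+b'w).
\]
Write $g=\gamma*(\sigma*g_0)$ in the first factor. The Cauchy--Schwarz
inequality gives
\begin{equation}\label{CS}
\Sigma_1^2\ll\frac{X\LL^C}{B'}\,\Sigma_2,\qquad
\Sigma_2=\sum_{v\in\Zz}\Bigl|\sum_c\overline{\gamma(c)}G(cv)\Bigr|^2.
\end{equation}
Expanding, $\Sigma_2$ is the sum of
$\kappa_1(p_1)\cdots\kappa_6(p_6)g(n)\overline{g(n')}$, with
$|\kappa_i|\le1$, over primes $p_i\sim P_i$ of $\cB$ and integers
satisfying
\begin{equation}\label{system}
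n=a+p_6w,\qquad p_5v=a+p_1w,\qquad p_2v=a+p_4w',\qquad n'=a+p_3w'.
\end{equation}

We first remove the tuples in which two primes coincide. Since
$p_i\nmid a$, a solution requires $p_1\ne p_5$ and $p_2\ne p_4$.
\begin{itemize}
\item[-] If $p_1\ne p_4$, then $v$ lies in one class modulo $p_1p_4$. So
$n$ and $n'$ run through progressions modulo $l'$ and $l$. By
\eqref{tame}, each tuple contributes $O(X\LL^C/P)$. There are
$O(P^2/z_0)$ tuples with a coincidence.
\item[-] If $p_1=p_4$, then $p_2\equiv p_5\bmod p_1$, and $n$ and $n'$
run through progressions modulo $p_5p_6$ and $p_2p_3$. Each tuple
contributes $O(X\LL^C/(BB'))$. There are $O(B^3B'(1+B'/B))$ such tuples.
\end{itemize}
In both cases the total is $O(XP\LL^C/z_0)$.

For distinct primes, \eqref{system} is equivalent to
\begin{equation}\label{shift}
l'n'-ln=ah_0,\qquad h_0=l'-l+p_3p_6(p_2-p_5).
\end{equation}
To see this, rewrite \eqref{shift} as
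\[
l(n-a)+ap_2p_3p_6=l'(n'-a)+ap_3p_5p_6.
\]
Under \eqref{system}, both sides equal $p_2p_3p_5p_6v$. Conversely, the
left side is divisible by $p_2p_3$ and the right side by $p_5p_6$, which
defines $v$. Then $p_1(n-a)=p_6(p_5v-a)$ and $p_4(n'-a)=p_3(p_2v-a)$,
which define $w$ and $w'$.

Now colour the primes of $\cB$ independently and uniformly with six
colours. Let $\cB_i$ consist of the primes $p\sim P_i$ of colour $i$. A
tuple lies in $\cB_1\times\dots\times\cB_6$ with probability $6^{-6}$ if
its entries are distinct, and with probability $0$ otherwise. Hence, for
some colouring,
\begin{equation}\label{colour}
\Sigma_2\ll|\Sigma(\cK_0)|+XP\LL^{-\infty},\qquad
\cK_0(\bp,\bp',h)=1_{h=h_0}\prod_{i=1}^6\kappa_i(p_i).
\end{equation}

Let $R$ be a fixed positive power of $\LL$, to be chosen, and let
$Y=\lfloor P/R^2\rfloor$. Let $\mathcal F$ be the set of rationals modulo
$1$ with denominator at most $R$, so that $|\mathcal F|\le R^2$. Put
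\[
\psi(h)=\frac{1_{1\le h\le Y}}{Y}\sum_{\xi\in\mathcal F}e(-\xi h),\qquad
\cK_{\rm maj}=\psi(h-h_0)\prod_{i=1}^6\kappa_i(p_i),\qquad
\cK_{\rm min}=\cK_0-\cK_{\rm maj}.
\]

\subsection{The minor arcs}

Let $\widehat\psi(\alpha)=\sum_h\psi(h)e(\alpha h)$. The points of
$\mathcal F$ are $R^{-2}$-spaced, so all but the one nearest to $\alpha$
contribute $O(R^4/Y)$. Thus $\widehat\psi\ll1$ everywhere, and
$\widehat\psi=1+O(1/R)$ within distance $R/P$ of $\mathcal F$.

The terms $l$ and $l'$ in $h_0$ only multiply rows and columns by numbers
of modulus $1$. So the symbol of $\cK_{\rm min}$ has norm at most
$|1-\widehat\psi(\alpha)|\,\|\mathsf E\|$, where
\[
\mathsf E=\bigl(e(\alpha p_3p_6(p_2-p_5))\bigr)_{\bp,\bp'},
\qquad\|\mathsf E\|\le P.
\]
By Dirichlet's theorem, $\alpha$ is within $R/(rP)$ of a reduced fraction
with denominator $r\le P/R$. If $r\le R$, the symbol has norm $O(P/R)$.

Suppose that $r>R$, and write $\langle\cdot\rangle$ for the distance to
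the nearest integer. Fixing $p_1,p_2,p_4,p_5$ gives a submatrix of
$\mathsf E_t=(e(\alpha tnn'))_{n,n'\sim B}$, with $t=p_2-p_5\ne0$. Schur's
test applied to $\mathsf E_t\mathsf E_t^*$ gives
$\|\mathsf E_t\|^2\ll\sum_{|n|\le B}\min(B,\langle\alpha tn\rangle^{-1})$.
Summing the squared norms of the blocks, we obtain
\[
\|\mathsf E\|^2\ll P\Bigl(BB'+\sum_{n\le BB'}\tau(n)
\min(B,\langle\alpha n\rangle^{-1})\Bigr).
\]
We have the classical estimate
\[
\sum_{n\le BB'}\min(B,\langle\alpha n\rangle^{-1})
\ll(BB'/r+1)(B+r\log r)\ll P\LL/R.
\]
Removing $\tau(n)$ by the Cauchy--Schwarz inequality gives
$\|\mathsf E\|^2\ll P^2\LL^2R^{-1/2}$. Hence the symbol of
$\cK_{\rm min}$ has norm $O(P\LL R^{-1/4})$ for every $\alpha$.

Let $\cK'$ be the part of $\cK_{\rm min}$ with $(h,ll')>1$. Modulo $p_1$,
$p_2$ and $p_3$ respectively, $h_0$ is congruent to
\[
p_6\bigl(p_4p_5+p_3(p_2-p_5)\bigr),\qquad p_5p_6(p_4-p_3),\qquad l'.
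\]
These integers are non-zero, since the primes are distinct, and each is
independent of the corresponding modulus. Exchanging $\bp$ and $\bp'$
changes the sign of $h_0$, so the same holds for $p_4,p_5,p_6$. Thus,
given five of the primes, at most $\LL$ values of the sixth divide $h_0$.
Also, in an interval of length $Y$, a proportion $O(1/z_0)$ of the
integers have a common factor with $ll'$. Consequently
\[
\|\cK'\|_1\ll P^2R^2\LL/z_0\ll P^2\LL^{-\infty}.
\]
By \eqref{trivial}, $\Sigma(\cK')\ll XP\LL^{-\infty}$. The symbol of
$\cK'$ has Hilbert--Schmidt norm at most
$(2R^2\|\cK'\|_1)^{1/2}\ll P\LL^{-\infty}$. We may therefore apply
Theorem~\ref{transfer} to $\cK_{\rm min}-\cK'$, with $M=2R^2$ and
$\vartheta\ll\LL R^{-1/4}$. This yields
\begin{equation}\label{minor}
\Sigma(\cK_{\rm min})\ll XP\LL^C\bigl(R^{-1/4}+R^2\LL^{-\eps K/2}\bigr).
\end{equation}

\subsection{The major arcs}

Fix $\xi\in\mathcal F$, with denominator $r$. Split each $\cB_i$ into
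$O(R^6)$ cells, each contained in a class modulo $r$ and in an interval
of length $P_iR^{-5}$. On a product of six cells, there is an integer
$h_1$ with $h_0\equiv h_1\bmod r$ and $h_0-h_1\ll YR^{-3}$. Replacing
$h_0$ by $h_1$ changes the part of the kernel attached to $\xi$ by
$O(P^2R^{-3})$ in $\ell^1$-norm. By \eqref{trivial}, the total cost over
all $\xi$ is $O(XP\LL^C/R)$.

Each product of cells now contributes
\[
\frac1Y\sum_uF(u)\sum_{1\le h\le Y}e(-\xi h)\,\overline{F'(u+ah_1+ah)},
\]
where $F=\kappa_1*\kappa_2*\kappa_3*g$ and
$F'=\bar\kappa_4*\bar\kappa_5*\bar\kappa_6*g$, the $\kappa_i$ being
restricted to the cells. Split $h$ into classes modulo $r$, and apply the
Cauchy--Schwarz inequality in $u$. We have $\|F\|_2^2\ll XP\LL^C$.
Lemma~\ref{short} applies to $F'$, with
\[
\kappa=\bar\kappa_4,\qquad
\alpha=\bar\kappa_5*\bar\kappa_6*\sigma*\gamma,\qquad Z=XP,\qquad W=|a|r,
\]
and with progressions of length $Y/r+O(1)$. So each product of cells
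contributes $O(XP\LL^{-\infty})$. There are $R^{O(1)}$ of them, whence
\begin{equation}\label{major}
\Sigma(\cK_{\rm maj})\ll XP\LL^C/R.
\end{equation}

\subsection{End of the proof}

Combining \eqref{CS}, \eqref{colour}, \eqref{minor} and \eqref{major}, we
find that
\[
\Sigma_1^2\ll X^2B^2\LL^C\bigl(R^{-1/4}+R^2\LL^{-\eps K/2}\bigr),
\]
where $C$ depends only on $k$. Take $R=\LL^{4(2A+C)}$, and then
$K\ge18(2A+C)/\eps$. This proves Proposition~\ref{typeII}, and with it
Theorems~\ref{main} and~\ref{average}. \qed

\end{document}
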